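\documentclass[a4paper, 11pt, leqno]{amsart}

\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}
\usepackage[shortlabels]{enumitem}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}

\title[From approximate to exact blow-up for cubic NLS]{From approximate to exact blow-up for cubic nonlinear Schr\"odinger equations, and a continuum of blow-up rates in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

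\begin{document}

\begin{abstract}
For the cubic nonlinear Schr\"odinger equation in $\R^d$, $d\geq3$, defocusing or focusing, we show that every approximate blow-up solution with polynomial bounds and an error vanishing to infinite order differs from an exact solution by a function that stays smooth in space. No stability or analyticity is assumed. As a consequence, for every $\frac12<\theta<\frac d{d+2}$ the focusing equation has Schwartz solutions that collapse at a point with $\|u(t)\|_{L^\infty}\sim(T-t)^{-\theta}$. These solutions follow self-similar compressible Euler flows with negative pressure, whose Cauchy problem is ill-posed. The proof neutralizes the instabilities with weak beams of very high frequency, which are part of the initial data.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the cubic nonlinear Schr\"odinger equation
\begin{equation}\label{eq:nls}
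\cE(u):=i\partial_tu+\Delta u-\kappa|u|^2u=0,\qquad (t,x)\in[0,T)\times\R^d,\quad d\geq3,
\end{equation}
which is defocusing for $\kappa=1$ and focusing for $\kappa=-1$. Its critical Sobolev exponent is $s_c=\frac d2-1$, and the blow-up rate dictated by scaling is $\|u(t)\|_{L^\infty}\sim(T-t)^{-1/2}$.

Constructions of singularities usually have two parts. One first finds an approximate solution. One then turns it into an exact solution through a stability analysis adapted to the profile. Our first result shows that for \eqref{eq:nls} the stability analysis can be omitted, provided the approximation is accurate to infinite order.

\begin{thm}\label{thm:exact}
Let $d\geq3$ and $\kappa=\pm1$. Let $U\in C^\infty([0,T)\times\R^d)$ be supported in a fixed ball of $\R^d$. Suppose that for some $A\geq1$ and all integers $k\geq0$,
\begin{equation}\label{eq:hyp}
\|U(t)\|_{H^k}+\|\partial_tU(t)\|_{H^k}\lesssim_k(T-t)^{-A(k+1)},
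\qquad
\|\cE(U)(t)\|_{L^2}\lesssim_k(T-t)^k.
\end{equation}
Then there are $T_0<T$ and a solution $u\in C^1([T_0,T);\cS(\R^d))$ of \eqref{eq:nls} such that $u-U$ extends to an element of $C([T_0,T];\cS(\R^d))$.
\end{thm}

Under \eqref{eq:hyp}, the linearized flow around $U$ may grow like $\exp((T-t)^{-c})$ in both time directions, so the error is too large for a perturbative argument. Growth of this kind is expected in the hydrodynamic regime of the focusing equation. Applying Theorem~\ref{thm:exact} in that regime gives a new family of singularities.

\begin{thm}\label{thm:blowup}
Let $d\geq3$, $\kappa=-1$ and $1<a<\frac d2$. Set $\alpha=\frac1{1+a}$ and $\nu=\frac{a-1}{a+1}$. There is $u_0\in\cS(\R^d)$ whose solution of \eqref{eq:nls} belongs to $C([0,T);\cS(\R^d))$ and blows up at a finite time $T$, at the origin only. There are smooth radial functions $P$ and $S$, with $0<P\leq P(0)=1$, such that, with $\tau=T-t$,
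\begin{equation}\label{eq:asymptotics}
\Bigl\|\tau^{1-\alpha}u(t,\tau^\alpha\,\cdot)-\sqrt P\,e^{iS/\tau^\nu}\Bigr\|_{L^\infty}=O(\tau^\nu)\quad\text{as }t\uparrow T.
\end{equation}
In particular,
\begin{equation}\label{eq:rates}
\|u(t)\|_{L^\infty}=\frac{1+o(1)}{(T-t)^{\frac a{1+a}}},
\qquad
\|u(t)\|_{\dot H^{s_c}}\gtrsim(T-t)^{-\nu}.
\end{equation}
Finally, $u(t)\to u^*$ in $L^2$, and $|x|^a|u^*(x)|$ has a positive limit as $x\to0$.
\end{thm}

\begin{rem}
The range of $a$ consists of all power singularities $|x|^{-a}$ that are stronger than the scale invariant one and are allowed by conservation of mass. For the physical equation, $d=3$, the proof also shows that $\|\nabla u(t)\|_{L^2}$ is comparable to $(T-t)^{-\frac{4a-3}{2a+2}}$. Thus Schwartz data realize every exponent in $(\frac14,\frac35)$. Adding translates of approximate solutions with disjoint supports gives blow-up at finitely many points, with a freely chosen rate at each.
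\end{rem}

\begin{rem}
Theorem~\ref{thm:exact} covers the energy supercritical defocusing equation in every dimension $d\geq5$, but we do not construct new defocusing singularities here. The proof is specific to the cubic power, for which a constant background intensity only rotates the phase. The exact solutions need not be radial, and we make no claim about their stability.
\end{rem}

\subsection{Historical background}

Bourgain \cite{Bourgain} asked whether smooth solutions of energy supercritical defocusing equations are global. Tao \cite{Tao} obtained blow-up for a defocusing Schr\"odinger system with a smooth force. For the scalar equation, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} obtained blow-up for certain powers in dimensions $d\geq5$. Their solutions follow imploding compressible Euler flows and grow faster than scaling predicts. Buck, Carballeira, G\'omez-Serrano and Shi \cite{BCGS} reached dimensions three and four with self-similar profiles of the full equation, and \cite{OpenAI} constructs stable blow-up on $\mathbb T^{12}$ for a large power. These scalar constructions all rest on a stability analysis of the profile. In \cite{MRRS,BCGS} it is essential that there are only finitely many unstable directions.

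A second method solves backward from the singular time, starting from a very accurate approximation. It goes back to Merle \cite{Merle} and Bourgain--Wang \cite{BW}, and was used by Shao, Wei and Zhang \cite{SWZ1} for the defocusing wave equation. It needs the error to decay faster than the backward linearized flow grows. For the real wave equation, where the linearization has exponentially growing modes, the same authors \cite{SWZ2} require a quantitative analyticity condition on the profile. Theorem~\ref{thm:exact} has no requirement of either kind.

For the focusing equation, blow-up has long been known from the virial identity \cite{Glassey}, but few singularities have been described. In dimension three these include self-similar solutions \cite{DF,DS}, blow-up on a circle \cite{HR,Zwiers}, and collapsing spheres \cite{MRS,HPR}. Each mechanism comes with its own rate. In high dimensions, concentration of a soliton gives a discrete set of rates for smooth data \cite{MRR}, and a continuous family of rates has been constructed in Sobolev spaces of finite order \cite{Li}.

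Zakharov and Kuznetsov \cite{ZK} studied collapse in the quasi-classical regime on physical grounds. Cao-Labora, G\'omez-Serrano, Shi and Staffilani \cite{CGSS} constructed self-similar solutions of the focusing hydrodynamic system and proposed them as possible blow-up profiles. The obstacle to this proposal is that the system is elliptic. Theorem~\ref{thm:blowup} confirms the proposal in the cubic case. To our knowledge, it gives the first blow-up solutions of the focusing equation in this regime, and the first continuum of blow-up rates for Schwartz solutions of the three dimensional cubic equation.

\subsection{Strategy of the proof}

Sections~\ref{sec:profile} and~\ref{sec:approx} construct the approximate solution for Theorem~\ref{thm:blowup}. Here ellipticity helps. The profile equations have no sonic point, so they can be solved for every admissible rate, and so can the equations for all the correctors.

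Section~\ref{sec:exact} proves Theorem~\ref{thm:exact} and can be read independently. With $\cN(u)=|u|^2u$, we have
\begin{equation}\label{eq:expand}
\cN(U+z)-\cN(U)=|U|^2z+2\re(\overline Uz)U+2|z|^2U+z^2\overline U+\cN(z).
\end{equation}
The first term generates a unitary flow. All linear instabilities come from the second term, which is a real function times $U$. By local smoothing, only the frequencies of $\re(\overline Uz)$ below a polynomial threshold matter. The third term is also a real function times $U$, and we use it to cancel these frequencies.

To do so, we include in $z$ a sum $h$ of beams that cross the support of $U$ at very high speed. Each beam has two nearby frequencies, whose interference produces one prescribed Fourier mode of $|h|^2$. In this way the low frequencies of $|h|^2$ reproduce any small real function, up to a function of time that is removed by a phase rotation. A fixed point argument selects the beams which cancel the instability of the solution they generate.

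One such correction reduces the error by an arbitrary power of a large parameter, while the frequency increases by a fixed power. The beams have amplitude a fixed power of the error. Hence the iteration converges in the Schwartz class. Near the singular time, the beams of any given step are far from the singularity and do not disturb it.

Acting on low frequencies through products of high frequency waves is a familiar idea in control theory \cite{AS}, in convex integration \cite{DLS,DaS}, and in the study of backreaction \cite{HL}. The mollification at each step and the superexponential sequence of frequencies are also borrowed from convex integration. The new point is to use free waves from smooth initial data as a feedback that cancels the instability.

\section{Self-similar profile equation}\label{sec:profile}

In this section and the next, $\kappa=-1$ and $a,\alpha,\nu$ are as in Theorem~\ref{thm:blowup}. Then
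\[
\nu=1-2\alpha>0,\qquad \gamma:=(d+2)\alpha-2>0.
\]
For $\rho>0$, the function $\sqrt\rho\,e^{i\phi}$ solves \eqref{eq:nls} if and only if
\begin{equation}\label{eq:madelung}
\partial_t\phi+|\nabla\phi|^2-\rho=\frac{\Delta\sqrt\rho}{\sqrt\rho},
\qquad
\partial_t\rho+2\dv(\rho\nabla\phi)=0.
\end{equation}
Write $\tau=T-t$, $r=|x|$ and $y=r/\tau^\alpha$. We drop the right-hand side of the first equation and set
\[
\rho_0=\tau^{2\alpha-2}P(y),\qquad\phi_0=\tau^{-\nu}S(y).
\]
With $w=\alpha y+2S'$, this gives
\begin{equation}\label{eq:profile}
\nu S+\alpha yS'+(S')^2=P,\qquad (y^{d-1}Pw)'=\gamma y^{d-1}P.
\end{equation}
Let $\mathcal H=\{(\tau,x):\tau\geq0\}\setminus\{(0,0)\}$. Profiles of this kind were found in \cite{CGSS}. We give a proof because we need their behavior at $\tau=0$.

\begin{lem}\label{lem:profile}
System \eqref{eq:profile} has a smooth even solution on $\R$, analytic near zero, with $P(0)=1$, $P>0$, and $P',S'<0$ for $y>0$. The functions $\rho_0,\phi_0$ extend smoothly to $\mathcal H$, and $\rho_0>0$ there.
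\end{lem}

\begin{proof}
Put $X=w/y$, so that $S'=y(X-\alpha)/2$. With $S(0)=1/\nu$, the system becomes
\[
X(y)=\frac\gamma{P(y)}\int_0^1\sigma^{d-1}P(\sigma y)\,d\sigma,
\qquad
P(y)=1+\frac\nu2\int_0^y\sigma(X(\sigma)-\alpha)\,d\sigma+\frac{y^2}4(X^2-\alpha^2).
\]
Substituting the first formula in the second gives a contraction on the even holomorphic functions with $|P-1|\leq\frac12$ on a small disc. This is the local solution. It has $X(0)=X_0:=\gamma/d\in(0,\alpha)$.

Set $Y=P/y^2$, $p_1=d(X-X_0)$ and $p_2=(\alpha-X)(X+1-\alpha)$. The second equation in \eqref{eq:profile} and the derivative of the first read
\[
yX'+X\frac{yP'}P=-p_1,\qquad X\,yX'-2Y\frac{yP'}P=p_2.
\]
Therefore
\begin{equation}\label{eq:phaseplane}
yX'=\frac{Xp_2-2Yp_1}{X^2+2Y},\qquad \frac{yP'}P=-\frac{Xp_1+p_2}{X^2+2Y}.
\end{equation}
As long as $P>0$, the integral formula gives $X>0$. We have $X'>0$ where $0<X\leq X_0$, and $X'<0$ where $X=\alpha$. Since $X(0)=X_0$, it follows that $X_0<X<\alpha$ for $y>0$. Then $yP'/P$ is negative and bounded. So the solution is global, with $P>0$ and $P',S'<0$.

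Since $Y\leq y^{-2}$, the first equation in \eqref{eq:phaseplane} gives $\alpha-X=O(y^{-c})$ at infinity, for some $c>0$. The second then gives $yP'/P=-2a+O(y^{-c})$, so $y^{2a}P$ has a positive limit. Returning to the first,
\[
y(\alpha-X)'=-\bigl(\alpha^{-1}+O(y^{-c})\bigr)(\alpha-X)+O(y^{-2/\alpha}),
\]
and hence $\alpha-X=O(y^{-1/\alpha})$.

Now let $\zeta=\tau/r^{1/\alpha}=y^{-1/\alpha}$, and write $\partial_r\phi_0=r^{-a}\tilde v(\zeta)$ and $\rho_0=r^{-2a}\tilde\rho(\zeta)$. We have just shown that $\tilde v$ is bounded and $\tilde\rho$ has a positive limit as $\zeta\downarrow0$. They solve
\begin{equation}\label{eq:infinity}
M\frac d{d\zeta}\binom{\tilde v}{\tilde\rho}=\binom{2a(\tilde\rho-\tilde v^2)}{2(d-1-3a)\tilde\rho\tilde v},
\qquad
M=I+\frac\zeta\alpha\begin{pmatrix}2\tilde v&-1\\2\tilde\rho&2\tilde v\end{pmatrix}.
\end{equation}
This system is regular at $\zeta=0$, so $\rho_0$ and $\nabla\phi_0$ are smooth on $\mathcal H$. So is $\phi_0$, because $\nu\phi_0=\tau(\rho_0-|\nabla\phi_0|^2)-\alpha x\cdot\nabla\phi_0$.
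\end{proof}

\section{Construction of the approximate solution}\label{sec:approx}

We say that $f$ has degree $k$ if $f(\sigma^{1/\alpha}\tau,\sigma x)=\sigma^kf(\tau,x)$ for all $\sigma>0$. Put $\ell=\tau^\alpha+|x|$. A smooth function on $\mathcal H$ has order $k$ if
\[
|\partial_\tau^j\partial_x^\beta f|\lesssim_{j,\beta}\ell^{\,k-j/\alpha-|\beta|}\quad\text{on bounded sets, for all }j,\beta.
\]
A smooth function of degree $k$ has order $k$. The degrees of $\rho_0$ and $\phi_0$ are $-2a$ and $1-a$. Throughout the paper, $\chi$ is a smooth radial cutoff with values in $[0,1]$, equal to one on the unit ball and supported in the ball of radius two.

\begin{prop}\label{prop:approx}
There is a function $U=\chi(x)\sqrt\rho\,e^{i\phi}+g$ satisfying \eqref{eq:hyp}, where $g\in C_c^\infty(\R^{1+d})$, $\rho\geq\rho_0/2$, $\rho-\rho_0$ has order $-2$, and $\phi-\phi_0$ has order $a-1$.
\end{prop}

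\begin{proof}
We first solve \eqref{eq:madelung} by formal series $\sum\rho_n$ and $\sum\phi_n$ of radial functions, smooth on $\mathcal H$, of degrees $-2a+2n(a-1)$ and $(2n-1)(a-1)$. The leading part of $\Delta\sqrt\rho/\sqrt\rho$ has degree $-2$, which is the degree of $\rho_1$. Thus the equations for $n\geq1$ are
\begin{equation}\label{eq:correctors}
\partial_t\phi_n+2\nabla\phi_0\cdot\nabla\phi_n-\rho_n=f_n,
\qquad
\partial_t\rho_n+2\dv(\rho_n\nabla\phi_0+\rho_0\nabla\phi_n)=\tilde f_n.
\end{equation}
The sources are polynomials in $\rho_0^{-1}$ and in the earlier terms and their derivatives. By induction they are radial, homogeneous, smooth on $\mathcal H$, and analytic in $x$ near $(\tau,x)=(1,0)$.

Denote by $P_n(y)$ and $S_n(y)$ the values of $\rho_n$ and $\phi_n$ at $\tau=1$, and impose $S_n(0)=0$. For $v=S_n'$, system \eqref{eq:correctors} is equivalent to
\begin{align*}
P_n&=wv+(1-2n)\nu\int_0^yv-f_n,\\
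2Pv&=-wP_n+y\int_0^1\sigma^{d-1}\bigl((\gamma+2n\nu)P_n+\tilde f_n\bigr)(\sigma y)\,d\sigma.
\end{align*}
Since $w=O(y)$, this is a contraction for odd holomorphic $v$ on a small disc. We thus have a solution for large $\zeta$.

Differentiate the first equation in \eqref{eq:correctors} in $r$, and factor the appropriate powers of $r$ out of $\partial_r\phi_n$ and $\rho_n$. The result is a linear system in $\zeta$, with smooth coefficients and sources on $[0,\infty)$. Its leading matrix is $M$ from \eqref{eq:infinity}, and
\[
\det M=(1+2\zeta\tilde v/\alpha)^2+2\zeta^2\tilde\rho/\alpha^2>0.
\]
So the solution extends smoothly to $\zeta=0$, and $\rho_n,\nabla\phi_n$ are smooth on $\mathcal H$. The same holds for $\phi_n$, by \eqref{eq:correctors} and the identity $(2n-1)\nu\phi_n=\tau\partial_\tau\phi_n+\alpha x\cdot\nabla\phi_n$. This completes the induction.

As $a>1$, the degrees tend to infinity. Multiply the terms with $n\geq1$ by $\chi(\tau/\delta_n^{1/\alpha},x/\delta_n)$, with $\delta_n\to0$ fast enough, and sum. As in Borel's lemma, we obtain $\rho,\phi$ with the stated properties, which solve \eqref{eq:madelung} up to errors of every order. Let $U^\flat=\chi\sqrt\rho\,e^{i\phi}$. Then
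\begin{equation}\label{eq:Ubounds}
|\partial_\tau^j\partial_x^\beta U^\flat|\lesssim_{j,\beta}\ell^{-a(1+2j+|\beta|)}.
\end{equation}
Moreover, $\cE(U^\flat)$ is smooth on $\{\tau\geq0\}$ and vanishes to infinite order at $(0,0)$.

It remains to make the error vanish to infinite order on all of $\{\tau=0\}$. Define a formal series $g=\sum_{j\geq1}g_j(x)\tau^j$ by requiring that $i(j+1)g_{j+1}$ be the $j$th Taylor coefficient in $\tau$ of
\[
\cE(U^\flat)+\Delta g+\cN(U^\flat+g)-\cN(U^\flat).
\]
By induction and \eqref{eq:Ubounds}, each $g_j$ is smooth, is supported in $|x|\leq2$, and vanishes to infinite order at $x=0$. Borel's lemma gives $g\in C_c^\infty(\R^{1+d})$ with this Taylor series. It vanishes to infinite order at $(0,0)$, so $\cE(U^\flat+g)$ is smooth on $\{\tau\geq0\}$. The Taylor series of this error at $\tau=0$ is zero. Together with \eqref{eq:Ubounds} and $\ell\geq\tau^\alpha$, this gives \eqref{eq:hyp}.
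\end{proof}

\section{From approximate to exact solutions}\label{sec:exact}

We now prove Theorem~\ref{thm:exact}. Apart from $\cE$, $\cN$ and $\chi$, the notation is independent of the preceding sections. Replacing $U(t)$ by $\overline{U(T-t)}$, we place the singular time at $t=0$ and work on an interval $(0,T]$.

\subsection{Functional setting}

Let $\|f\|_{\Sigma^k}=\sum_{|\gamma|+|\gamma'|\leq k}\|x^\gamma\partial^{\gamma'}f\|_{L^2}$. In exponents, $C$ denotes a constant depending only on $d$. We fix an integer $b$ large compared with these constants, and then an integer $\mu_*$ large compared with $b$.

One correction step depends on integers $m\geq\mu\geq\mu_*$, a large number $\Lambda$, and times with $\Lambda^{-1}\leq t_*$ and $4t_*\leq T\leq1$. Set
\begin{gather*}
\lambda=\Lambda^{16},\qquad\delta=\Lambda^{-3b},\qquad R=\Lambda^{6b},\qquad N=\Lambda^{10b},\\
\varepsilon(t)=\Lambda^{-\mu}\Bigl(\frac t{t+\sqrt{t_*}}\Bigr)^m,\qquad\eta(t)=\Lambda^{-b}\varepsilon(t)^2.
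\end{gather*}
The beams will have frequency $N$ and amplitude $\varepsilon$. They will produce potentials of frequency $\lambda$ and size $\eta$. The function $\varepsilon$ is increasing, and $\varepsilon(Kt)\leq K^m\varepsilon(t)$ for $K\geq1$. We write
\[
B=\{|x|\leq2\Lambda\},\quad Q=\chi(x/\Lambda)\chi(D/\Lambda),\quad\Pi=\chi(D/\lambda),\quad\|f\|_s=\|\langle D/\lambda\rangle^sf\|_{L^2}.
\]
Until Subsection~\ref{subsec:iteration}, implicit constants depend only on $d$, $m$ and the orders of the norms and derivatives involved. A quantity is \emph{negligible} if it is $O_k(\Lambda^{-k})$ for every $k$. For $t\geq t_*$, the number $\eta(t)$ is bounded below by a power of $\Lambda$ depending on $m$, so negligible terms can be absorbed in all bounds involving $\eta(t)$.

\begin{prop}\label{prop:step}
Let $u\in C^1((0,T];\cS)$ and $F=\cE(u)$. Suppose that on $[t_*^2,T]$,
\begin{gather}
\|u\|_{L^2}+\|u\|_{L^\infty}+\|\partial_tu\|_{L^2}\leq\Lambda,\label{eq:H1}\\
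\|(1-Q)u\|_{L^2}+\|(1-Q)F\|_{L^2}\leq\varepsilon(t_*)^2,\label{eq:H2}\\
\|F(t)\|_{L^2}\leq\varepsilon(t)^3.\label{eq:H3}
\end{gather}
If $\Lambda$ is large in terms of $d$ and $m$, there are a real $\theta\in C^\infty([0,T])$ and $z\in C^1([0,T];\cS)$ with the following properties, for all $k\geq0$.
\begin{enumerate}[\textup{(\roman*)}]
\item We have $|\theta'|\leq\Lambda^{-\mu}$ and $\|z\|_{\Sigma^k}+\|\partial_tz\|_{\Sigma^k}\lesssim\Lambda^{-\mu/2}N^k$.
\item For $t\leq t_*^2$, we have $\theta=0$, $\cE(z)=0$ and $\|z(t)\|_{L^2(\R^d\setminus\mathcal A)}\lesssim t^k$, where $\mathcal A=\{Nt_*\leq|x|\leq6N\}$.
\item On $[t_*^2,T]$, we have $\|\cE(e^{-i\theta}u+z)\|_{L^2}\leq\varepsilon(t_*)^{1/2}$.
\end{enumerate}
\end{prop}

We set up its proof. Let
\[
\Xi=\{\xi\in(2\Lambda)^{-1}\mathbb Z^d:|\xi|\leq\lambda^2\},\qquad J=\#\Xi\leq\Lambda^C.
\]
Fix a smooth $\beta:\R\to[0,1]$, supported in $[t_*,2]$ and equal to one on $[2t_*,1]$, with $|\beta^{(j)}|\lesssim t_*^{-j}$. Define
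\[
\sigma=J\beta^2\varepsilon^2,\qquad\theta(t)=2\kappa\int_0^t\sigma,\qquad W=\beta e^{-i\theta}Qu,\qquad G=\beta e^{-i\theta}QF.
\]
The claims about $\theta$ are immediate. The functions $W,G$ are supported in $B$ and vanish for $t\leq t_*$. By Bernstein's inequality,
\[
|\partial_x^\gamma W|\lesssim\Lambda^{1+|\gamma|},\qquad|\partial_x^\gamma\partial_tW|\lesssim\Lambda^{C+|\gamma|},\qquad\|G(t)\|_s\lesssim\varepsilon(t)^3.
\]

We will use three standard facts, which reduce to the case $\lambda=1$ by scaling. Multiplication by a function with $|\partial^\gamma g|\lesssim\lambda^{|\gamma|}$ is bounded for every norm $\|\cdot\|_s$. For $s\geq0$, we have $\|fg\|_s\lesssim\|f\|_{L^\infty}\|g\|_s+\|g\|_{L^\infty}\|f\|_s$. Finally,
\[
\|f\|_{L^\infty}\lesssim\lambda^{d/2}\|f\|_d,\qquad\|f\|_{-d}\lesssim\lambda^{d/2}\|f\|_{L^1},\qquad\|\Pi f\|_{L^\infty}\lesssim\lambda^{d/2}\|f\|_s\quad(s\in\R).
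\]

\subsection{The linearized operator}

Removing the low frequencies of $\re(\overline Wz)$ from the linearization around $W$ leaves the operator
\[
\cL z=\kappa|W|^2z+2\kappa W(1-\Pi)\re(\overline Wz).
\]
It satisfies $\|\cL z\|_s\lesssim\Lambda^2\|z\|_s$. We recall the local smoothing estimate \cite{CS,Sjolin,Vega}: on $[0,t]$ with $t\leq1$, and for $s\in\R$,
\begin{equation}\label{eq:smoothing}
\|\langle x\rangle^{-2}y\|_{L^2_tH^{s+1/2}}\lesssim\|y(0)\|_{H^s}+\|(i\partial_t+\Delta)y\|_{L^1_tH^s}.
\end{equation}

\begin{lem}\label{lem:linear}
If $(i\partial_t+\Delta)y=\cL y+f$, then for all $s\in\R$ and $t\leq T$,
\[
\|y(t)\|_s\lesssim\|y(0)\|_s+\int_0^t\|f\|_s.
\]
\end{lem}

\begin{proof}
Let $Y=\sup_{[0,t]}\|y\|_s$, and let $Y_0$ be the right-hand side above. Put $\Gamma=\langle D/\lambda\rangle^s$. The operator $[\Gamma,|W|^2]\Gamma^{-1}$ has norm $O(\Lambda^3/\lambda)$ on $L^2$. Since $|W|^2$ is real, the $L^2$ estimate for $\Gamma y$ gives
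\[
Y\lesssim Y_0+\Lambda^3\lambda^{-1}Y+\Lambda\|(1-\Pi)\Gamma(\overline Wy)\|_{L^2_tL^2}.
\]
The operator $\Gamma\overline W\Gamma^{-1}\langle x\rangle^2$ has norm $O(\Lambda^4)$ on $L^2$ and on $H^1$, as one sees by commuting the polynomial $\langle x\rangle^2$ through $\Gamma^{-1}$. It therefore has this norm on $H^{1/2}$. The symbol of $1-\Pi$ vanishes for $|\xi|\leq\lambda$, so \eqref{eq:smoothing} yields
\[
\|(1-\Pi)\Gamma(\overline Wy)\|_{L^2_tL^2}\lesssim\lambda^{-1/2}\Lambda^4\|\langle x\rangle^{-2}\Gamma y\|_{L^2_tH^{1/2}}\lesssim\Lambda^{-4}(Y_0+\Lambda^2Y).
\]
Thus $Y\lesssim Y_0+\Lambda^{-1}Y$. This proves the claim when $\Lambda$ is large in terms of $s$. For bounded $\Lambda$ it follows from Gronwall's inequality.
\end{proof}

The next lemma says that waves of frequency $O(N)$ travel at speed $O(N)$.

\begin{lem}\label{lem:speed}
On $[0,t]$, let $(i\partial_t+\Delta)y=\cL y+f$, where $|f|\lesssim|y|$ and $\|y\|_{H^k}\lesssim N^k$ for all $k$. Let $\Omega\subset\R^d$, and assume that $B\subset\Omega$ or $t\leq t_*$. If $K\geq1$, $KNt\geq1$, and $y(0)$ vanishes within distance $KNt$ of $\Omega$, then
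\[
\sup_{[0,t]}\|y\|_{L^2(\Omega)}\lesssim K^{-k}\quad\text{for all }k.
\]
\end{lem}

\begin{proof}
Take cutoffs $\chi_0,\dots,\chi_{2k}$ that equal one on $\Omega$, vary at scale $KNt$, and satisfy $\chi_jy(0)=0$ and $\chi_{j+1}=1$ near $\operatorname{supp}\chi_j$. Each commutes with $\cL$ on $[0,t]$. Let $Y_j=\sup_{[0,t]}\|\chi_jy\|_{L^2}$. Splitting frequencies at $NK^{1/2}$ gives
\[
\|[\Delta,\chi_j]y\|_{L^2}\lesssim\frac{\|\chi_{j+1}y\|_{H^1}}{KNt}\lesssim\frac{NK^{1/2}Y_{j+1}+NK^{-k}}{KNt}.
\]
By Lemma~\ref{lem:linear} and Gronwall's inequality, $Y_j\lesssim K^{-1/2}Y_{j+1}+K^{-k}$. Since $Y_{2k}\lesssim1$, the claim follows.
\end{proof}

\subsection{The beams}

For $\xi\in\Xi$, choose unit vectors $\omega_\xi\perp\xi$ such that
\[
|\omega_\xi\pm\omega_{\xi'}|\geq\frac1{10J}\quad\text{for }\xi\neq\xi'.
\]
They can be chosen one at a time. Indeed, $\xi^\perp$ contains a great circle because $d\geq3$, and $2J$ balls of radius $1/(10J)$ cannot cover it.

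A family of \emph{amplitudes of size $E$} consists of smooth functions $A_\xi^\pm$, supported in $[t_*,2]$, with $|\partial^jA_\xi^\pm|\lesssim E\delta^{-j}$. To such a family we associate the solution of $(i\partial_t+\Delta)h=0$ with
\[
h(0,x)=\sum_{\xi\in\Xi}\sum_\pm A_\xi^\pm\Bigl(-\frac{x\cdot\omega_\xi}{2N}\Bigr)\,\chi\Bigl(\frac{x-(x\cdot\omega_\xi)\omega_\xi}R\Bigr)\,e^{i(N\omega_\xi\pm\xi/2)\cdot x},
\]
and the intensity
\[
I(t,x)=\sum_{\xi\in\Xi}\bigl|A_\xi^+(t)e^{i\xi\cdot x/2}+A_\xi^-(t)e^{-i\xi\cdot x/2}\bigr|^2.
\]
The datum $h(0)$ is supported in $\{2Nt_*\leq|x|\leq5N\}$.

\begin{lem}\label{lem:beams}
Let $g$ be supported in $B$, with $|\partial^\gamma g|\lesssim\Lambda^C\lambda^{|\gamma|}$. On $[0,T]$ we have $|h|\lesssim\Lambda^CE$, and
\begin{align}
\|h\|_s&\lesssim EN^C(N/\lambda)^s\qquad(s\geq0),\label{eq:h1}\\
\|gh\|_s&\lesssim E\Lambda^C(N/\lambda)^s\qquad(s\in\R),\label{eq:h2}\\
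\|g(|h|^2-I)\|_{-d}+\|gh^2\|_{-d}&\lesssim E^2\Lambda^{C-3b}.\label{eq:h3}
\end{align}
\end{lem}

\begin{proof}
Estimate \eqref{eq:h1} is clear at $t=0$, and the norm is conserved. Write one term of $h(0)$ as $a(x)e^{ip\cdot x}$, with $p=N\omega_\xi\pm\xi/2$. It evolves into
\[
e^{ip\cdot x-i|p|^2t}(e^{it\Delta}a)(x-2tp).
\]
Since $N\delta\geq R$, we have $\int|\zeta|^j|\widehat a(\zeta)|\,d\zeta\lesssim E\delta^{-1}R^{-j}$. Hence $e^{it\Delta}a-a$ and all derivatives of $e^{it\Delta}a$ of positive order are $O(E\Lambda^{-3b})$. This gives the pointwise bound. It also gives \eqref{eq:h2}, because $\|e^{ip\cdot x}f\|_s\lesssim\langle p/\lambda\rangle^s\|f\|_{|s|}$.

For $x\in B$, the transverse cutoff equals one at $x-2tp$, since $R\gg\lambda^2$. As $\xi\perp\omega_\xi$,
\[
a(x-2tp)=A_\xi^\pm\Bigl(t-\frac{x\cdot\omega_\xi}{2N}\Bigr)=A_\xi^\pm(t)+O(E\Lambda^{-3b}).
\]
Also, $|p|^2=N^2+|\xi|^2/4$ for both signs. So, on $B$ and up to $O(E^2\Lambda^{C-3b})$, the products in $|h|^2$ with equal $\xi$ add up to $I$. Up to the same error, the other products in $|h|^2$, and all those in $h^2$, are plane waves of amplitude $O(E^2)$ and frequency at least $N/(20J)$. This proves \eqref{eq:h3}.
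\end{proof}

Let $\cV$ be the set of continuous real functions $V$ on $[0,T]\times\R^d$ that vanish for $t\leq2t_*$, have spatial spectrum in $\{|\xi|\leq2\lambda\}$, and satisfy
\[
|V(t,x)|\leq\eta(t),\qquad|V(t,x)-V(t',x)|\leq\Lambda^{2b}\eta(t)(t-t')\quad(t'\leq t).
\]
It is convex. By Bernstein's inequality and the Arzel\`a--Ascoli theorem, it is compact for locally uniform convergence.

Extend $V\in\cV$ by zero for $t<0$ and by $V(T)$ for $t>T$. Let $V_\xi(t)$ be the Fourier coefficients of $\chi(x/(2\Lambda))V(t,x)$ on the cube $[-2\pi\Lambda,2\pi\Lambda]^d$. Let $V_\xi^\delta(t)=\int V_\xi(t-\delta t')\varphi(t')\,dt'$, where $\varphi$ is a fixed smooth probability density supported in $[0,1]$. We define
\begin{equation}\label{eq:amplitudes}
A_\xi^-=\beta\varepsilon,\qquad A_\xi^+=\frac{\beta V_\xi^\delta}{2\varepsilon}.
\end{equation}
Then $|\partial^jA_\xi^\pm(t)|\lesssim\varepsilon(t)\delta^{-j}$. Moreover,
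\begin{equation}\label{eq:intensity}
|I-\sigma-V|\lesssim\Lambda^{C-b}\eta(t)\quad\text{on }[0,T]\times B.
\end{equation}
To see this, note that on this set
\[
I=\sigma+\sum_{\xi\in\Xi}|A_\xi^+|^2+\re\sum_{\xi\in\Xi}V_\xi^\delta e^{i\xi\cdot x}.
\]
Both $|A_\xi^+|^2$ and $|V_\xi^\delta-V_\xi|$ are at most $\Lambda^{-b}\eta$. The coefficients with $|\xi|>\lambda^2$ satisfy $|V_\xi|\lesssim\eta(\lambda/|\xi|)^k$ for every $k$. This gives \eqref{eq:intensity}.

\subsection{Selection of the beams}

For $V\in\cV$, let $h$ be given by \eqref{eq:amplitudes}, and consider
\begin{equation}\label{eq:z}
\begin{gathered}
(i\partial_t+\Delta)z=\cL z+f(z),\qquad z(0)=h(0),\\
f(z)=2\kappa(|z|^2-\sigma-V)W+\kappa z^2\overline W+\kappa\cN(z)-G.
\end{gathered}
\end{equation}

\begin{lem}\label{lem:nonlinear}
Problem \eqref{eq:z} has a unique solution $z\in C^1([0,T];\cS)$. It satisfies \textup{(i)} and \textup{(ii)} of Proposition~\ref{prop:step}. For $t_*\leq t\leq T$,
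\begin{equation}\label{eq:key}
\begin{gathered}
\sup_{[0,t]}\|z\|_{L^2(B)}\lesssim\Lambda^C\varepsilon(t),\\
|\Pi\re(\overline Wz)(t)|\lesssim\Lambda^{C-b}\eta(t),\qquad|\partial_t\Pi\re(\overline Wz)(t)|\lesssim\Lambda^{C+b}\eta(t).
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: existence.} Fix $\bar t\in[t_*,T]$ and $\varepsilon(\bar t)\leq E\leq\Lambda^{1-\mu}$. In this step we work on $[0,\bar t]$, and $h$ may come from any amplitudes of size $E$. Write $z=h+w_1+w_2$, where $w_1,w_2$ vanish at $t=0$ and
\[
(i\partial_t+\Delta-\cL)w_1=\cL h,\qquad(i\partial_t+\Delta-\cL)w_2=f(z).
\]
Lemma~\ref{lem:linear} and \eqref{eq:h2}, followed by \eqref{eq:smoothing} with $s=-\frac12$, give
\begin{equation}\label{eq:w1}
\|w_1\|_s\lesssim E\Lambda^C(N/\lambda)^s\quad(s\in\R),\qquad\|w_1\|_{L^2_tL^2(B)}\lesssim E\Lambda^CN^{-1/2}.
\end{equation}
Local existence in $H^d$ and persistence of the Schwartz class are standard. As long as $\|w_2\|_d\leq E$, we have $\|z\|_{L^\infty}\lesssim EN^C$, and hence $\|f(z)\|_s\lesssim EN^C\|z\|_s+E^2\Lambda^C$ for $s\geq0$. Since $\mu_*$ is large, $EN^C\leq\Lambda^{-1}$. Lemma~\ref{lem:linear} and Gronwall's inequality give
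\begin{equation}\label{eq:w2}
\|w_2\|_s\lesssim E^2N^C(N/\lambda)^s\qquad(s\geq0).
\end{equation}
For $s=d$ this closes the bootstrap. So $z$ exists on $[0,\bar t]$, with $\|z\|_{H^k}\lesssim EN^{C+k}$.

\emph{Step 2: proof of \textup{(i)} and \textup{(ii)}.} Apply Step 1 to \eqref{eq:amplitudes}, with $\bar t=T$ and $E=\Lambda^{-\mu}$. The function $\cE(z)$ is supported in $B$ and is $O(EN^C)$ in $L^2$. Therefore
\[
\frac d{dt}\|\langle x/N\rangle^kz\|_{L^2}\lesssim N^{-1}\|\langle x/N\rangle^{k-1}\nabla z\|_{L^2}+EN^C.
\]
For $|\gamma|+|\gamma'|\leq k$, we have the interpolation inequality
\[
\|(x/N)^\gamma(D/N)^{\gamma'}z\|_{L^2}\lesssim\|\langle x/N\rangle^kz\|_{L^2}+\|\langle D/N\rangle^kz\|_{L^2}.
\]
Gronwall's inequality now gives $\|z\|_{\Sigma^k}\lesssim EN^{C+k}$. The equation gives the same bound for $\partial_tz$, and (i) follows.

For $t\leq t_*$ we have $\cE(z)=0$. The support of $z(0)$ is at distance at least $Nt_*$ from $\R^d\setminus\mathcal A$. Lemma~\ref{lem:speed} with $K=t_*/t$ proves (ii), because $K\geq t^{-1/2}$ when $t\leq t_*^2$.

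\emph{Step 3: truncation of the beams.} We prove \eqref{eq:key} at a fixed time $\bar t\in[t_*,T]$. Let $K=\Lambda^{1/m}$, and multiply the amplitudes \eqref{eq:amplitudes} by $\chi(t/(K\bar t))$. The new amplitudes agree with the old ones on $[0,\bar t]$. They have size $E=\Lambda\varepsilon(\bar t)$, because $\varepsilon(2K\bar t)\lesssim\Lambda\varepsilon(\bar t)$. Let $\tilde z$ solve \eqref{eq:z} with the corresponding datum and the same $V$.

The data of $z$ and $\tilde z$ agree for $|x|\leq2KN\bar t$, and $|f(z)-f(\tilde z)|\lesssim|z-\tilde z|$ by Step 1. By Lemma~\ref{lem:speed}, the difference $z-\tilde z$ is negligible in $L^2(B)$ on $[0,\bar t]$. Furthermore,
\begin{equation}\label{eq:dt}
\partial_t(\overline Wz)=(\partial_t\overline W+i\Delta\overline W)z+i\Delta(\overline Wz)-2i\dv(z\nabla\overline W)-i\overline W\bigl(\cL z+f(z)\bigr).
\end{equation}
So replacing $z$ by $\tilde z$ changes each quantity in \eqref{eq:key} by a negligible amount.

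\emph{Step 4: the low frequencies.} Decompose $\tilde z=h+w_1+w_2$ as in Step 1, and let $w=w_1+w_2$. By \eqref{eq:w1} and \eqref{eq:w2},
\[
\|w\|_{L^\infty_tL^2}\lesssim E\Lambda^C,\qquad\|w\|_{L^2_tL^2(B)}\lesssim E\Lambda^CN^{-1/2}.
\]
Together with $|h|\lesssim\Lambda^CE$, this gives the first bound in \eqref{eq:key}.

Now expand $f(\tilde z)$. The quadratic terms containing $w$ are supported in $B$, and we estimate them in $L^1$. The terms $(|h|^2-\sigma-V)W$ and $h^2\overline W$ are covered by \eqref{eq:h3} and \eqref{eq:intensity}. The terms $\cN(\tilde z)$ and $G$ are $O(E^3N^C)$ in $L^2$. Since $E^2=\Lambda^{b+2}\eta(\bar t)$, we obtain
\begin{align*}
\int_0^{\bar t}\|f(\tilde z)\|_{-d}&\lesssim\Lambda^C\bigl(E^2N^{-1/2}+E^2\Lambda^{-3b}+\Lambda^{-b}\eta(\bar t)\bigr)+E^3N^C\lesssim\Lambda^{C-b}\eta(\bar t),\\
\sup_{[0,\bar t]}\|f(\tilde z)\|_{-d}&\lesssim\Lambda^CE^2\lesssim\Lambda^{C+b}\eta(\bar t).
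\end{align*}
Lemma~\ref{lem:linear} gives $\|w_2\|_{-d}\lesssim\Lambda^{C-b}\eta(\bar t)$. Finally, apply $\Pi$ to $\overline W\tilde z$ and to \eqref{eq:dt}. The terms linear in $h$ or $w_1$ are negligible, by \eqref{eq:h2} and \eqref{eq:w1} with $s$ large and negative. The other terms are controlled by $\Lambda^C\|w_2\|_{-d}$ and, in \eqref{eq:dt}, by $\Lambda^C\|f(\tilde z)\|_{-d}$. This proves \eqref{eq:key}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
For $V\in\cV$, let $z$ solve \eqref{eq:z}, and set
\[
\Phi(V)=-\beta(t/2)\,\Pi\re(\overline Wz).
\]
Since $b$ is large, \eqref{eq:key} shows that $\Phi$ maps $\cV$ into itself. Only the values of $V$ for $|x|\leq4\Lambda$ enter \eqref{eq:z}, and convergence in $\cV$ implies locally uniform convergence of all spatial derivatives. So $\Phi$ is continuous, by continuous dependence for \eqref{eq:z} in $H^d$. The Schauder--Tychonoff theorem gives a fixed point $V$. It remains to prove (iii) for the corresponding $z$.

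Let $\tilde u=e^{-i\theta}u$, so that $\cE(\tilde u)=e^{-i\theta}F+2\kappa\sigma\tilde u$. From \eqref{eq:expand} and \eqref{eq:z},
\begin{align*}
\cE(\tilde u+z)={}&(e^{-i\theta}F-G)+2\kappa\sigma(\tilde u-W)-2\kappa W\bigl(V+\Pi\re(\overline Wz)\bigr)\\
&+\kappa\bigl[\cN(W+z)-\cN(W)-\cN(\tilde u+z)+\cN(\tilde u)\bigr].
\end{align*}
The last bracket is $O(\Lambda|\tilde u-W||z|)$ pointwise.

For $t\geq4t_*$, the third term vanishes because $V=\Phi(V)$. The others are $O(\Lambda^C\varepsilon(t_*)^2)$ in $L^2$, by \eqref{eq:H2}. For $t_*^2\leq t\leq4t_*$, we have
\[
\|F\|_{L^2}+\sigma+\|z\|_{L^2(B)}+\|u\|_{L^2(\R^d\setminus B)}\lesssim\Lambda^C\varepsilon(t_*),
\]
by \eqref{eq:H2}, \eqref{eq:H3} and \eqref{eq:key}. So all four terms are $O(\Lambda^C\varepsilon(t_*))$ in $L^2$. As $\varepsilon(t_*)\leq\Lambda^{-\mu_*}$, this proves (iii).
\end{proof}

\subsection{Iteration}\label{subsec:iteration}

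\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Constants may now depend on $U$. Set $c=1/(8Ad)$ and $q=40bd$, and fix an integer $L\geq16q/c$. For a large $\Lambda_0$, define
\[
\Lambda_{n+1}=\Lambda_n^q,\qquad t_n=\Lambda_n^{-c},\qquad T=\sqrt{t_0}.
\]
Let $\mu_0=\mu_*$ and $\mu_n\in\{\mu_{n-1},\mu_{n-1}+1\}$; the choice is made below. Starting from $u_0=U$, we apply Proposition~\ref{prop:step} with
\[
(\Lambda,t_*,\mu,m)=(\Lambda_n,t_n,\mu_n,L\mu_n),
\]
and put $u_{n+1}=e^{-i\theta_n}u_n+z_n$. We claim that this is possible whenever $\Lambda_n\geq\Lambda^*(\mu_n)$, for a threshold $\Lambda^*(\mu)$ that does not depend on $n$. Assume that the earlier steps have been performed.

The frequencies $N_l=\Lambda_l^{10b}$ with $l<n$ satisfy $N_l\leq\Lambda_n^{1/(4d)}$. By \eqref{eq:hyp} and (i), on $[t_n^2,T]$,
\[
\|u_n\|_{\Sigma^k}+\|\partial_tu_n\|_{\Sigma^k}\lesssim_{k,\mu_n}\Lambda_n^{(k+1)/(4d)}.
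\]
This gives \eqref{eq:H1}, and $\|\cE(u_n)\|_{\Sigma^k}\lesssim_{k,\mu_n}\Lambda_n^{(k+3)/4}$ for $k\geq d$. Since $\|(1-Q)f\|_{L^2}\lesssim_k\Lambda_n^{-k}\|f\|_{\Sigma^k}$, we obtain \eqref{eq:H2} by taking $k$ large in terms of $\mu_n$.

We verify \eqref{eq:H3}. If $n=0$, then $\varepsilon_0(t)$ is bounded below on $(0,T]$ by a power of $t$ that does not depend on $\Lambda_0$, and \eqref{eq:hyp} applies. Let $n\geq1$. For $t\geq t_{n-1}^2\geq\sqrt{t_n}$, we have $\varepsilon_n(t)\geq2^{-L\mu_n}\Lambda_n^{-\mu_n}$. On the other hand, (iii) gives
\[
\|\cE(u_n)(t)\|_{L^2}\leq t_{n-1}^{L\mu_{n-1}/4}\leq\Lambda_n^{-4\mu_{n-1}}\leq\Lambda_n^{-3\mu_n-1}.
\]
This proves \eqref{eq:H3} for these times.

For $t\leq t_{n-1}^2$, property (ii) gives $u_n=U+\sum_{l<n}z_l$ and
\[
\cE(u_n)=\cE(U)-\kappa\Bigl(\cN(u_n)-\cN(U)-\sum_{l<n}\cN(z_l)\Bigr).
\]
The bracket is a sum of at most $(n+1)^3\leq t^{-1}$ products. Each contains two different functions among $U,z_0,\dots,z_{n-1}$. The annuli $\mathcal A_l$ are disjoint from each other and from the support of $U$. So (i), (ii) and \eqref{eq:hyp} give $\|\cE(u_n)(t)\|_{L^2}\lesssim_{k,\mu_n}t^k$ for all $k$. In this range $\varepsilon_n(t)\geq t^{q\mu_n/c}(t/2)^{L\mu_n}$, and \eqref{eq:H3} follows. The claim is proved.

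Enlarge $\Lambda^*(\mu)$ so that it exceeds the implicit constants in (i) for $m=L\mu$ and $k\leq\mu$. Take $\Lambda_0\geq\Lambda^*(\mu_0)$. Let $\mu_n=\mu_{n-1}+1$ if $\Lambda_n\geq\Lambda^*(\mu_{n-1}+1)$, and $\mu_n=\mu_{n-1}$ otherwise. Then every step can be performed, $\mu_n\to\infty$, and
\[
\|z_n\|_{\Sigma^k}+\|\partial_tz_n\|_{\Sigma^k}\leq\Lambda_n^{1+10bk-\mu_n/2}\qquad(k\leq\mu_n).
\]
For each $k$ these bounds are summable in $n$, and so are the bounds for $\theta_n'$. Hence $u_n$ converges in $C^1_{\mathrm{loc}}((0,T];\cS)$ to
\[
u=e^{-i\Theta}U+v,\qquad\Theta=\sum_n\theta_n,\qquad v\in C^1([0,T];\cS).
\]
By (iii), $\cE(u)=0$.

Finally, $\theta_n(t)$ vanishes unless $t\geq t_n^2\geq\Lambda_n^{-1}$, and $|\theta_n|\leq\Lambda_n^{-\mu_n}$. Since $\mu_n\to\infty$, we get $\Theta(t)=O(t^k)$ for every $k$. By \eqref{eq:hyp}, $(e^{-i\Theta}-1)U\to0$ in $\cS$ as $t\downarrow0$. Thus $u-U\in C([0,T];\cS)$, and reversing time completes the proof.
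\end{proof}

\section{Blow-up in the hydrodynamic regime}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
We return to the notation of Section~\ref{sec:approx}. Apply Theorem~\ref{thm:exact} to the function $U$ of Proposition~\ref{prop:approx}, and translate $T_0$ to zero. We obtain a Schwartz solution
\[
u=\chi\sqrt\rho\,e^{i\phi}+v,\qquad v\in C([0,T];\cS).
\]
It stays smooth away from the origin. For $|x|\leq1$, the orders of $\rho-\rho_0$ and $\phi-\phi_0$ give
\[
\bigl|\sqrt\rho\,e^{i\phi}-\sqrt{\rho_0}\,e^{i\phi_0}\bigr|\lesssim\ell^{\,a-2}+\ell^{-1}\lesssim\tau^{-\alpha}.
\]
For $|x|\geq1$, both $u$ and $\rho_0$ are bounded. Multiplying by $\tau^{1-\alpha}$ proves \eqref{eq:asymptotics}.

Since $\max P=1$ and $1-\alpha=a/(1+a)$, the first claim in \eqref{eq:rates} follows. Sobolev embedding and \eqref{eq:asymptotics} give the second:
\[
\|u(t)\|_{\dot H^{s_c}}\gtrsim\|u(t)\|_{L^d(|x|\leq\tau^\alpha)}\gtrsim\tau^{2\alpha-1}.
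\]
As $\chi\sqrt\rho\lesssim|x|^{-a}$ and $a<d/2$, dominated convergence shows that $u(t)$ converges in $L^2$. The limit satisfies $|x|^a|u^*(x)|\to\tilde\rho(0)^{1/2}>0$ as $x\to0$.

We also record the gradient rate stated in the introduction. We have $|\nabla(\sqrt\rho\,e^{i\phi})|\lesssim\ell^{-2a}$. Since $S'<0$, the reverse inequality holds on $\tau^\alpha\leq|x|\leq2\tau^\alpha$ for small $\tau$. Thus $\|\nabla u(t)\|_{L^2}^2$ is comparable to $\tau^{\alpha(d-4a)}$ whenever $4a>d$, and in particular for $d=3$.
\end{proof}

\end{document}
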